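\documentclass[12pt]{amsart}
\usepackage{amssymb}
\title{Free group subfactors of factors with infinite microstates entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newcommand{\sa}{{\operatorname{sa}}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\cov}{\operatorname{cov}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\F}{\mathbb F}
\newcommand{\CF}{\mathbb C[\mathbb F]}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\epsilon}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{introthm}{Theorem}
\theoremstyle{remark}
\newtheorem{remark}[subsection]{Remark}
\newtheorem{notation}[subsection]{Notation}
\begin{document}
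\begin{abstract}
Let $M$ be a II$_1$ factor of infinite $1$-bounded entropy, for instance one generated by an operator of finite microstates free entropy. We show that $M$ contains the free group factor $L(\F_\infty)$. This answers von Neumann's problem for all factors that are not strongly $1$-bounded. More generally, the copy of $L(\F_\infty)$ can be chosen free from any given subalgebra of finite entropy. For amenable subalgebras of $L(\F_n)$ this proves Popa's weak free complementation conjecture. It follows that every positive element of $M$ is the positive part of an $R$-diagonal element of $M$. We also show that the tuples of finite free entropy are dense in $M$.
\end{abstract}
\maketitle

\section{Introduction.}

Let $(M,\tau)$ be a II$_1$ factor with separable predual, and let $b\in M$ be positive. Nica, Shlyakhtenko and Speicher \cite{nss} considered Voiculescu's microstates free entropy $\chi(y)$ \cite{v2,v98} among all $y$ with $(y^*y)^{1/2}=b$. They proved that it is largest for the $R$-diagonal element $ub$, where $u$ is a Haar unitary $*$-free from $b$. They also proved that all maximizers have this form when the maximum is finite. Their theorem takes the unitary $u$ as given. It can always be adjoined to $M$, and it exists in the ultrapower $M^\omega$ \cite{popa95}. Finding it in $M$ itself runs into two well-known problems. The first is von Neumann's problem for factors: does every non-amenable II$_1$ factor contain $L(\F_2)$? The second is Popa's weak free complementation conjecture \cite{popa24,bdh}: every amenable subalgebra of $L(\F_n)$, $n\ge2$, should be free from some Haar unitary of $L(\F_n)$.

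Positive answers to these questions have relied on additional structure. Gaboriau and Lyons \cite{gl} found free group subfactors in wreath product factors. Guionnet and Shlyakhtenko \cite{gs} identified the factors generated by small smooth perturbations of the semicircular law. Boschert, Davis and Hiatt \cite{bdh} verified Popa's conjecture for the maximal amenable masas then known; see \cite{shl26} for recent work on free complementation. Free entropy has served mainly to exclude structure, such as Cartan subalgebras and tensor decompositions. The invariant behind those applications is the $1$-bounded entropy $h$ of Jung \cite{jung} and Hayes \cite{hayes}. Unlike the free entropy dimension $\delta_0$, which depends on the generators by \cite{openai}, it depends only on the algebra.

In this paper we show that infinite entropy alone produces exact freeness.

We write $h(P:M)$ for the $1$-bounded entropy of a subalgebra $P$ in the presence of $M$, and $h(M)=h(M:M)$. The definition is recalled in \S\ref{sect:defs}. A factor with $h(M)<\infty$ is called strongly $1$-bounded. One has $h(M)=\infty$ if $M$ has generators with $\delta_0>1$. This covers the free group factors, and all factors generated by two or more self-adjoint variables of finite joint free entropy. One has $h(P:M)<\infty$ if $P$ is amenable, and also if $P$ is a II$_1$ factor that has property (T), has property $\Gamma$, has a Cartan subalgebra, or is not prime. See \cite{jung,hayes,hjke} for these facts.

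\begin{introthm}\label{thm:A}
Let $M$ be a II$_1$ factor with separable predual and $h(M)=\infty$. Then
\begin{enumerate}
\item[(a)] If $P\subset M$ is a von Neumann subalgebra with $h(P:M)<\infty$, then $M$ contains a copy of $L(\F_\infty)$ which is free from $P$.
\item[(b)] $M$ contains $L(\F_\infty)$, and every amenable subalgebra of $M$ is free from some Haar unitary of $M$.
\item[(c)] For every positive $b\in M$ there is an $R$-diagonal $y\in M$ with $(y^*y)^{1/2}=b$. Thus the maximum of $\chi$ found in \cite{nss} is attained in $M$.
\end{enumerate}
\end{introthm}

Property (a) characterizes the factors of infinite entropy, since if $h(M)<\infty$ it fails for $P=M$.

By a \emph{noise} we mean a countable free family of $(0,1)$-semicircular variables which lies in a tracial von Neumann algebra containing $M$ and is free from $M$. Free perturbations of a tuple by a noise were studied by Brown \cite{brown}. Our second theorem says that they can be carried out inside $M$.

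\begin{introthm}\label{thm:B}
Let $h(M)=\infty$ and $h(P:M)<\infty$. Let $V\in M_\sa^m$ and $t>0$, let $(Z,Z')$ be a noise in which $Z$ is an $m$-tuple, and put $Q=W^*(P,V+\sqrt t\,Z,Z')$. Then
\begin{enumerate}
\item[(a)] For every $\eps>0$ there is a trace-preserving embedding $\theta:Q\to M$ which is the identity on $P$ and satisfies $\|\theta(V+\sqrt t\,Z)-V\|_2\le\sqrt{mt}+\eps$.
\item[(b)] The $m$-tuples of finite microstates free entropy are $\|\cdot\|_2$-dense in $M_\sa^m$.
\end{enumerate}
\end{introthm}

We do not claim that $P$ and the free subfactor generate $M$. The method gives nothing when $h(M)<\infty$, so von Neumann's problem is not settled here for strongly $1$-bounded factors.

The proof has two parts. In Section 2 we show that a sufficiently large family of microstates, evaluated at a suitable single element of $M$, comes close to almost every Gaussian matrix. In Section 3 we turn this into exact freeness by successive approximation, along the lines of Sinai's factor theorem as proved by Ornstein \cite{ornstein}. Several ingredients adapt known ideas. Lemma \ref{lem:int} is a finite-dimensional form of Popa's intertwining argument. Proposition \ref{prop:clt} is a martingale central limit theorem in Wasserstein distance; compare \cite{emz}. The comparison of polynomial and Bayes estimators in Lemma \ref{lem:mmse} is the mechanism behind the inequality $\chi\le\chi^*$ \cite{bcg,jp}. The innovation process of Lemma \ref{lem:innov} comes from classical filtering, and free versions of it appear in \cite{bcg,dab}. The results of \cite{openai} are not used.

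\section{Approximation of Gaussian matrices by microstates.}

Fix a II$_1$ factor $M$ with separable predual and a von Neumann subalgebra $P$. We count microstates of $M$ in ensembles (Definition \ref{def:ens}). The section is devoted to the following statement.

\begin{theorem}\label{thm:gauss}
For every $\eps>0$ there is a number $K(\eps)$ with the following property. Let $(\Omega_n)$ be an ensemble of microstates of sizes $N_n$, and let $A_n\subset\Omega_n$ satisfy $|A_n|\ge e^{K(\eps)N_n^2}$. Then there is $Y\in\CF$ such that, along a subsequence, a Ginibre matrix of size $N_n$ lies within $\|\cdot\|_2$-distance $\eps$ of $\{\pi(Y):\pi\in A_n\}$ with probability tending to one.
\end{theorem}

\begin{notation}\label{not}
The following conventions are in force.
\begin{itemize}
\item $\tr$ is the normalized trace on $M_N$. We regard $M_N$ as a real Euclidean space with $\langle x,y\rangle=\Re\tr(x^*y)$ and norm $\|\cdot\|_2$. The operator norm is $\|\cdot\|$. For tuples, $\|x\|_2^2=\sum\|x_i\|_2^2$.
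\item A Ginibre matrix $G$ is a centered Gaussian vector in $M_N$ with covariance $(2N^2)^{-1}\mathrm{id}$. For a random matrix $X$ we put $\|X\|_{L^2}=(\E\|X\|_2^2)^{1/2}$, so that $\|G\|_{L^2}=1$.
\item For a real-linear operator $L$ on $M_N$, $\|L\|$ is its operator norm and $|L|=\|LG\|_{L^2}$ is its normalized Hilbert--Schmidt norm.
\item $E$ is a finite generating set of $SL_3(\mathbb Z)$. By property (T) there is $C_0\ge1$ such that, in any unitary representation $\varphi$, every vector $v$ is within $C_0\max_{e\in E}\|\varphi(e)v-v\|$ of an invariant vector.
\item For each of infinitely many $k$ we fix an irreducible representation $\varphi_k:SL_3(\mathbb Z)\to U(k)$ and a unital copy of $M_k$ in $M$.
\item $u_1,u_2,\dots$ is a $\|\cdot\|_2$-dense sequence of unitaries of $M$. It contains all the sets $\varphi_k(E)$ and a dense set of unitaries of $P$.
\item $\F$ is the free group on the symbols $u_i$, and $E_k\subset\F$ is a set of $|E|$ symbols representing $\varphi_k(E)$. Elements of $\CF$ are also regarded as elements of $M$.
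\end{itemize}
\end{notation}

\subsection{Definition of the entropy.}\label{sect:defs}
A microstate of size $N$ is a homomorphism $\pi:\F\to U(N)$, extended to $C^*(\F)$. Let $\Gamma(n,N)$ be the set of those with $|\tr\pi(g)-\tau(g)|<1/n$ for all words $g$ of length at most $n$ in $u_1,\dots,u_n$. For finite $F\subset\F$ put
$$d_F(\pi,\pi')=\min_{U\in U(N)}\max_{g\in F}\|\pi(g)-U\pi'(g)U^*\|_2 .$$
Let $\cov(\,\cdot\,,F,\eps)$ be the least number of closed $d_F$-balls of radius $\eps$ that cover a set, and let
$$h(F,\eps)=\inf_n\limsup_{N\to\infty}N^{-2}\log\cov(\Gamma(n,N),F,\eps).$$
Then $h(P:M)$ is the supremum of $h(F,\eps)$ over $\eps>0$ and over finite sets $F$ whose image lies in $P$. This is the orbital form of the definition in \cite[Appendix A]{hayes}; see also \cite{hjke}. We use the same formula when $P$ is not diffuse.

\begin{definition}\label{def:ens}
An ensemble is a sequence of sets $\Omega_n\subset\Gamma(n,N_n)$, with $N_n\to\infty$, which has the following properties.
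\begin{enumerate}
\item[(E1)] There are a finite $F_0\subset\F$ and $\eps_0>0$ such that $d_{F_0}(\pi,\pi')>\eps_0$ for distinct $\pi,\pi'\in\Omega_n$.
\item[(E2)] For every $\gamma>0$ there is $l$ such that, for large $n$, every $\pi\in\Omega_n$ and every contraction $y$ with $\max_{i\le l}\|[\pi(u_i),y]\|_2\le1/l$ satisfy $\|y-\tr y\|_2\le\gamma$.
\item[(E3)] If $g\in\F$ has image in $P$, then $\max_{\pi,\pi'\in\Omega_n}\|\pi(g)-\pi'(g)\|_2\to0$.
\end{enumerate}
\end{definition}

From now on we write $N$ for $N_n$. By (E1) and a volume estimate, $\log|\Omega_n|=O(N^2)$.

\begin{lemma}\label{lem:ens}
If $h(M)=\infty$ and $h(P:M)<\infty$, then for every $K>0$ there is an ensemble with $|\Omega_n|\ge e^{KN^2}$.
\end{lemma}
\begin{proof}
Let $H=\max(h(P:M),0)$. Choose $F_0$ and $\eps_0$ so that $a=h(F_0,\eps_0)>K+H+2$, and so that the monotone function $h(F_0,\cdot)$ is continuous at $\eps_0$. For $j\ge2$, let $R(j,n,N)$ be the set of $\pi\in\Gamma(n,N)$ for which some projection $p$ satisfies $1/j\le\tr p\le1-1/j$ and $\|[\pi(u_i),p]\|_2<1/n$ for all $i\le n$. We claim that for some $n(j)$,
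\begin{equation}\label{eq:red}
\limsup_NN^{-2}\log\cov(R(j,n(j),N),F_0,\eps_0)<a .
\end{equation}

Choose $a'>a$ with $(1-1/j)a'<a$. Then choose $\eps'<\eps_0$ and $n'$ so that $\cov(\Gamma(n',N),F_0,\eps')\le e^{a'N^2}$ for large $N$. Given $\pi\in R(j,n,N)$, compress each $\pi(u_i)$ by $p$ and by $1-p$ and take unitary polar parts. This gives microstates $\pi_1,\pi_2$ of sizes $N',N''\le(1-1/j)N$.

For large $n$ we have $d_{F_0}(\pi,\pi_1\oplus\pi_2)<\eps_0-\eps'$, and $\pi_1,\pi_2$ lie in $\Gamma(n',\cdot)$. Indeed, a sequence of counterexamples would give an embedding of $M$ into an ultraproduct commuting with a non-trivial projection $p$. Since $M$ is a factor, compression by $p$ or by $1-p$ would then reproduce $\tau$, a contradiction. The covering number in \eqref{eq:red} is therefore at most $Ne^{(1-1/j)a'N^2}$ for large $N$, which proves the claim.

Now fix $n$, and let $F$ consist of the first $n$ elements of $\F$ with image in $P$. Take $n''\ge n,n(2),\dots,n(n)$ such that $\cov(\Gamma(n'',N),F,1/n)\le e^{(H+1)N^2}$ for large $N$. Remove the sets $R(j,n(j),N)$, $j\le n$, from $\Gamma(n'',N)$. By \eqref{eq:red}, for some large $N=N_n$ the remainder has an $\eps_0$-separated subset with at least $e^{(a-1)N^2}$ elements. At least $e^{KN^2}$ of them lie in one $d_F$-ball of radius $1/n$. Conjugate these so that they are within $1/n$ of its center on $F$, and call the resulting set $\Omega_n$.

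Properties (E1) and (E3) are clear. If (E2) failed, an ultraproduct of elements of the $\Omega_n$ would have non-scalar relative commutant. Lifting a non-trivial projection from it, we would find that some of these elements had been removed.
\end{proof}

For the rest of the section an ensemble is fixed. The phrase ``for large $n$'' allows dependence on the ensemble and on all data chosen earlier, but not on $\pi\in\Omega_n$ or on $A\subset\Omega_n$.

\begin{remark}\label{rmk}
Two elementary facts will be used repeatedly.

(a) Let $F\subset\F$ be finite and $\gamma>0$. There is a symmetric probability measure $\nu$ on $\F$, whose support has size bounded in terms of $|F|$ and $\gamma$, such that
$$\|\varphi(s)\varphi(\nu)v-\varphi(\nu)v\|\le\gamma\|v\|\qquad(s\in F)$$
in every unitary representation $\varphi$. Take $\nu=\mu^{*l}$ with $\mu=\frac12\delta_e+\frac1{4|F|}\sum_{s\in F}(\delta_s+\delta_{s^{-1}})$. Since $0\le\varphi(\mu)\le1$, the sum over $s$ of the squared left sides is $4|F|\langle(1-\varphi(\mu))\varphi(\mu)^{2l}v,v\rangle\le2|F|\,\|v\|^2/l$.

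(b) The mean of a random vector of norm at most $r$ in a Hilbert space is within $r/\sqrt q$ of the average of some $q$ of its values. This follows by taking independent samples.
\end{remark}

\begin{lemma}\label{lem:avg}
For every $\gamma>0$ there is a finitely supported probability measure $\nu$ on $\F$ such that the following hold for large $n$ and all $\pi\in\Omega_n$. Let $a,b$ have law $\nu$, let $\zeta$ be uniform on $\{1,i\}$, all independent, and put $Tx=\zeta\pi(a)x\pi(b)$. Then
\begin{enumerate}
\item[(a)] $\|\E\,\pi(a)x\pi(a)^*-\tr x\|_2\le\gamma\|x\|$ for $x\in M_N$.
\item[(b)] $|\E\,T^*LT-c(L)|\le\gamma\|L\|$ for every real-linear operator $L$ on $M_N$. Here $c(L)$ is the orthogonal projection of $L$ onto the complex scalars.
\end{enumerate}
\end{lemma}
\begin{proof}
Apply Remark \ref{rmk}(a) to the conjugation representation and use (E2). This gives a symmetric $\nu$ for which $\Phi(x)=\E\,\pi(a)x\pi(a)^*-\tr x$ satisfies $\|\Phi(x)\|_2\le\frac\gamma3\|x\|$.

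The non-commutative little Grothendieck inequality \cite{haag} states that a bounded linear map $\Phi$ from a $C^*$-algebra to a Hilbert space satisfies
$$\sum\|\Phi x_j\|^2\le\|\Phi\|^2\Big(\Big\|\sum x_j^*x_j\Big\|+\Big\|\sum x_jx_j^*\Big\|\Big).$$
Expand $X\in M_N\otimes M_N$ as $\sum x_j\otimes f_j$ with the $f_j$ orthonormal. Both sums on the right are then partial traces, of $X^*X$ and of $XX^*$. Hence $\|(\Phi\otimes\mathrm{id})X\|_2\le\frac{\sqrt2\gamma}3\|X\|$.

Averaging over $\zeta$ replaces $L$ by its complex-linear part. This is an element of $M_N\otimes M_N^{\rm op}$ of norm at most $\|L\|$. Averaging over $a$ and then over $b$, and using the last estimate in each leg, gives (b).
\end{proof}

We measure the size of $A\subset\Omega_n$, as seen by $g\in\F$, in two ways. Let $C_\eps(g,A)$ be $N^{-2}$ times the logarithm of the least number of cells in a partition of $A$ such that $\pi(g)$ has $\|\cdot\|_2$-diameter at most $\eps$ on each cell. A volume estimate gives
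\begin{equation}\label{eq:vol}
C_\eps(g,A)\le2\log(5/\eps)\qquad(\eps\le1).
\end{equation}
Let $O_\eta(g,A)$ be $N^{-2}$ times the logarithm of the largest size of a subset of $A$ whose distinct members satisfy $\langle\pi(g),\pi'(g)\rangle\le\eta$. For finite $S\subset\F$ put $O_\eta(S,A)=\max_{g\in S}O_\eta(g,A)$. The next three lemmas bound $O_\eta$ from below.

\begin{lemma}\label{lem:int}
Let $F\subset\F$ be finite, let $\gamma,\eta\in(0,1)$, and put $\beta=\eta^4/4$. There is $S\subset\F$, with $|S|$ bounded in terms of $|F|$ and $\gamma$, such that the following holds for large $n$. Every non-empty $A\subset\Omega_n$ can be split into at most $N^3\exp(|S|\,O_\eta(S,A)N^2)$ pieces, each with a base point $\pi_0\in A$, so that for each $\pi$ in the piece some contraction $\xi$ satisfies
$$\|\xi\|_2^2\ge\beta,\qquad\|\pi(s)\xi-\xi\pi_0(s)\|_2\le\gamma\quad(s\in F).$$
\end{lemma}
\begin{proof}
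Take $\nu$ from Remark \ref{rmk}(a), and let $S=\supp\nu$. For each $g\in S$ choose a maximal subset as in the definition of $O_\eta(g,A)$. By maximality, $A$ splits into at most $\exp(|S|\,O_\eta(S,A)N^2)$ sets on each of which $\langle\pi(g),z_g\rangle>\eta$ for all $g\in S$, with fixed unitaries $z_g$.

On any non-empty subset of such a set, the mean of $\pi(g)$ has $\|\cdot\|_2$-norm at least $\eta$. So the function
$$f(\pi,\pi_0)=\sum_g\nu(g)\langle\pi(g),\pi_0(g)\rangle\le1$$
has mean at least $\eta^2$ over pairs from the subset. For some $\pi_0$, therefore, $f(\pi,\pi_0)\ge\eta^2/2$ for a proportion at least $\eta^2/2$ of the $\pi$. Make these $\pi$ a piece, remove them, and repeat. This stops after $O(N^2)$ rounds.

Put $\xi=\sum_g\nu(g)\pi(g)\pi_0(g)^*$. Then $\Re\tr\xi=f(\pi,\pi_0)\ge\eta^2/2$. The intertwining estimate is Remark \ref{rmk}(a) for the representation $x\mapsto\pi(g)x\pi_0(g)^*$.
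\end{proof}

\begin{lemma}\label{lem:base}
For each $\eta\in(0,1)$ there are $\delta_0>0$ and a finite $S\subset\F$ such that, for large $n$, $O_\eta(S,A)\ge\delta_0$ whenever $|A|\ge e^{N^2}$.
\end{lemma}
\begin{proof}
Use Lemma \ref{lem:int} with $F=F_0\cup\{u_1,\dots,u_l\}$, where $l$ is large and $\gamma$ is small. Then $\|[\pi(u_i),\xi\xi^*]\|_2\le2\gamma$ for $i\le l$. By (E2), $\xi\xi^*$ is as close as we wish to the scalar $\tr\xi\xi^*\ge\beta$. Hence $\xi$ is as close as we wish to $\|\xi\|_2U$, where $U$ is a unitary polar part of $\xi$. For suitable $l$ and $\gamma$ this gives $d_{F_0}(\pi,\pi_0)\le\eps_0$, so $\pi=\pi_0$ by (E1). All pieces are therefore singletons, and $\delta_0=1/(2|S|)$ works.
\end{proof}

Call $A\subset\Omega_n$ \emph{$(k,\gamma)$-pinned} if $\pi(e)$ has diameter at most $\gamma$ on $A$ for each $e\in E_k$. The point of the next lemma is that its constants do not depend on the ensemble.

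\begin{lemma}\label{lem:zoom}
For $\eps,\eta\in(0,1)$ there are $\gamma=\gamma(\eps,\eta)\in(0,1)$ and $C=C(\eps,\eta)\ge1$ with the following property. Given $k$ as in Notation \ref{not} and $u\in\F$, there is a finite $S\subset\F$ such that, for large $n$, every non-empty $(k,\gamma)$-pinned set $A$ satisfies
$$C_\eps(u,A)\le C\,\big(O_\eta(S,A)+k^{-2}\big).$$
\end{lemma}
\begin{proof}
Suppose that on $A'\subset A$ the matrix $\pi(u)$ stays within $r\in[\eps/2,1]$ of a contraction $z$. We shall split $A'$ into at most $\exp\big(C'(O_\eta(S,A)+k^{-2})N^2\big)$ sets on which the same holds with radius $(1-\beta/4)r$. Here $C'$ depends only on $\eps$ and $\eta$. Starting from $z=0$, $r=1$ and iterating then proves the lemma.

Let $x_\pi=(\pi(u)-z)^*(\pi(u)-z)$, so that $\|x_\pi\|\le4$ and $\tr x_\pi\le r^2$. Take $\nu$ from Lemma \ref{lem:avg} and put $q=\lceil\gamma^{-2}\rceil$. By Remark \ref{rmk}(b), for each $\pi$ there are $a_1,\dots,a_q\in\supp\nu$ with
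\begin{equation}\label{eq:dix}
\Big\|\frac1q\sum_j\pi(a_j)x_\pi\pi(a_j)^*-\tr x_\pi\Big\|_2\le8\gamma .
\end{equation}
Split $A'$ according to the tuple $(a_j)$. The number of tuples does not depend on $n$. To each part apply Lemma \ref{lem:int} with $F=\{u,a_1,\dots,a_q\}\cup E_k$. The size of this $F$ is bounded in terms of $\gamma$. Let $S$ be the union, over all tuples, of the sets supplied by that lemma.

Since $A$ is pinned, $\|[\pi_0(e),\xi]\|_2\le2\gamma$ for $e\in E_k$. By stability of matrix units, $\pi_0$ is within $o(1)$ on $E_k$ of a conjugate of $\varphi_k^{\oplus\lfloor N/k\rfloor}\oplus1$. The commutant of this representation has real dimension at most $4N^2/k^2$ for large $n$, and $\xi$ is within $3C_0\gamma$ of it. So we can split each piece into at most $(3/\gamma)^{4N^2/k^2}$ sets, on each of which a single contraction $\xi$ satisfies $\|\xi\|_2^2\ge\beta$ and
$$\|\pi(s)\xi-\xi\pi_0(s)\|_2\le C_1\gamma\qquad(s\in F).$$
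Here $C_1$, like $C_2$ below, is an absolute constant.

On such a set $\|[\pi(a_j),\xi\xi^*]\|_2\le2C_1\gamma$. Hence \eqref{eq:dix} gives $\tr(x_\pi\xi\xi^*)\ge\beta\tr x_\pi-C_2\gamma$. Put $z'=z(1-\xi\xi^*)+\xi\pi_0(u)\xi^*$. Then
$$\pi(u)-z'=(\pi(u)-z)(1-\xi\xi^*)+(\pi(u)\xi-\xi\pi_0(u))\xi^* .$$
Using $(1-\xi\xi^*)^2\le1-\xi\xi^*$ we obtain
$$\|\pi(u)-z'\|_2\le\big((1-\beta)r^2+C_2\gamma\big)^{1/2}+C_1\gamma\le(1-\beta/4)r,$$
provided $\gamma$ is small in terms of $\eps$ and $\eta$. Replacing $z'$ by the nearest contraction does not increase this distance. The factors $e^{o(N^2)}$ in the count are absorbed by the term $k^{-2}$.
\end{proof}

We next couple an almost orthogonal family with a Gaussian matrix.

\begin{lemma}\label{lem:couple}
Let $\delta,\eta\in(0,1]$ with $\eta<1$, and let $N$ be large in terms of them. Let $z_1,\dots,z_\ell\in M_N$ be unit vectors with $\langle z_w,z_{w'}\rangle\le\eta$ for $w\ne w'$, where $\ell=\lfloor e^{\delta N^2}\rfloor$. Then there are $1$-Lipschitz maps $\Theta_1,\dots,\Theta_\ell$ of $M_N$ and a random index $w$ with the following property. If $G''$ is a Ginibre matrix independent of $w$, then $G'=\Theta_w(G'')$ is a Ginibre matrix, and $R=G'-G''-\sqrt\delta\,z_w$ satisfies
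$$\E\|R\|_2^2\le2\eta\delta,\qquad|\E\langle R,G'\rangle+\delta/2|\le\eta\delta,\qquad\E\langle R,iG'\rangle=0 .$$
\end{lemma}
\begin{proof}
Let $w$ be the index that maximizes $\langle z_w,G'\rangle$ for a Ginibre matrix $G'$. Given $w$, the law of $G'$ is the Gaussian measure conditioned on a convex cone, of measure $p_w$ say. Let $\Theta_w$ be the Brenier map from the Gaussian measure to this law. It is the gradient of a convex function, and it is $1$-Lipschitz by Caffarelli's contraction theorem \cite{caff}.

Put $\Delta=G'-G''$. Talagrand's inequality \cite{tal} gives
$$\E\|\Delta\|_2^2\le N^{-2}\sum_wp_w\log(1/p_w)\le\delta .$$
Comparing with orthonormal vectors by the Sudakov--Fernique inequality, we get
$$\E\langle z_w,\Delta\rangle=\E\langle z_w,G'\rangle\ge(1-o(1))\sqrt{(1-\eta)\delta}\ge(1-\eta)\sqrt\delta .$$
Thus $\E\langle z_w,G'\rangle$ and $\|\Delta\|_{L^2}$ both lie in $[(1-\eta)\sqrt\delta,\sqrt\delta]$. Also $\E\langle\Delta,G'\rangle=\frac12\E\|\Delta\|_2^2$. The first two assertions follow.

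For the third, note that $\E\langle\nabla f(G),iG\rangle=0$, because the Gaussian measure is invariant under multiplication by $e^{it}$. Apply this to $f=\max_w\langle z_w,\cdot\rangle$ and to the potentials of the $\Theta_w$.
\end{proof}

The following proposition adds up many such steps. Each step is first rotated by unitaries of $M$, which keeps the errors from accumulating coherently.

\begin{proposition}\label{prop:clt}
Let $\eta\in(0,1/16]$ and $\Lambda\in\mathbb N$. There are $\eps_1\in(0,1)$ and $B\ge1$, depending only on $\eta$ and $\Lambda$, with the following property. Given $\delta\in(0,1]$, $m\ge1$ and a finite $S\subset\F$, there are finite sets $S'\subset\F$ and $\mathcal Y\subset\CF$, and positive numbers
$$\lambda\le e^{-\Lambda\delta/3},\qquad s\le1\quad\text{with}\quad s^2\ge(1-\eta)(1-\lambda^2),$$
such that the following holds for large $n$. Suppose that a non-empty $A\subset\Omega_n$ satisfies
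\begin{enumerate}
\item[(i)] $O_\eta(S,A')\ge\delta$ for all $A'\subset A$ with $|A'|\ge e^{-Bm\delta N^2}|A|$;
\item[(ii)] $C_{\eps_1}(g,A)\le m\delta$ for all $g\in S'$.
\end{enumerate}
Then there are a random pair $(\pi,Y)\in A\times\mathcal Y$ and Ginibre matrices $G,\widetilde G$, with $\widetilde G$ independent of $(\pi,Y)$, such that
\begin{equation}\label{eq:clt}
\|G-\lambda\widetilde G-s\,\pi(Y)\|_{L^2}\le6\sqrt\eta\,s .
\end{equation}
Moreover $\|\pi(Y)-\Sigma\|_2\le\sqrt\eta$ for a random matrix $\Sigma$ with $\E\tr|\Sigma|^2=1$ and $\E\tr|\Sigma|^4\le3$.
\end{proposition}
\begin{proof}
Choose $q\in\mathbb N$ and $\rho>0$, with $\rho^{-2}\in\mathbb N$, so that $q^{-1/2}$ and $\rho^2$ are at most $\eta/(4\sqrt\Lambda)$. Put
$$J=\Lambda\rho^{-2},\qquad\eps_1=\tfrac13\sqrt{\eta/J},\qquad B=(2q+3)J,\qquad\sigma=\rho\sqrt\delta,$$
$$\alpha=(1+\sigma^2/2)^{-1},\qquad\lambda=\alpha^J,\qquad s^2=\sigma^2\sum_{j=1}^J\alpha^{2j}=\frac{2\alpha}{1+\alpha}(1-\lambda^2).$$
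Then $\lambda$ and $s$ obey the stated bounds, and $1-\lambda\le\Lambda\delta/2$. Take $\nu$ from Lemma \ref{lem:avg} with $\gamma=\eta\sqrt\delta/4$, and let $S'=S\cup\supp\nu$.

\emph{The random choices.} We make $J$ successive choices, and let $\mathcal F_j$ be the $\sigma$-algebra generated by the first $j$ of them. They determine sets $A=A^{0}\supset A^{1}\supset\dots$ and $1$-Lipschitz maps $\Psi_j:M_N\to M_N$, starting from $\Psi_0=\mathrm{id}$. Suppose $j-1$ choices have been made. Let $L$ be the Gaussian mean of the derivative of $\Psi_{j-1}-\alpha^{j-1}\mathrm{id}$, so that $\|L\|\le2$.

By Lemma \ref{lem:avg}(b) and Remark \ref{rmk}(b), each $\pi\in A^{j-1}$ admits $q$ triples $(\zeta_l,a_l,b_l)$ such that the operators $T^{(l)}x=\zeta_l\pi(a_l)x\pi(b_l)$ satisfy
\begin{equation}\label{eq:rot}
\Big|\frac1q\sum_lT^{(l)*}LT^{(l)}-c(L)\Big|\le2\gamma+q^{-1/2}|L| .
\end{equation}
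By (ii), there is $A'\subset A^{j-1}$ of relative size at least $e^{-(2qm+1)\delta N^2}$ on which the triples are constant and all the $\pi(a_l),\pi(b_l)$ have diameter at most $\eps_1$. Fix the operators $T^{(l)}$ coming from one element of $A'$.

For each $g\in S$, partition $A'$ into at most $e^{m\delta N^2}$ cells on which $\pi(g)$ has diameter at most $\eps_1$. Discard every cell with fewer than $e^{-m\delta N^2}|A'|/(2|S|)$ elements. At least half of $A'$ survives. By (i), there are $g\in S$ and survivors $\pi_1,\dots,\pi_\ell$ such that the vectors $z_w=\pi_w(g)$ satisfy the hypothesis of Lemma \ref{lem:couple}.

The $j$-th choice consists of an index $w$ as in that lemma, a uniform $l\le q$, and a uniform sign, all independent. Put
$$T_j=\pm T^{(l)},\qquad v_j=T_jz_w,\qquad y_j=\pm\zeta_la_lgb_l\in\CF,$$
and let $A^j$ be the cell of $\pi_w$ in the partition belonging to $g$. Then $v_j$ is unitary, and $\|\pi(y_j)-v_j\|_2\le3\eps_1$ for $\pi\in A^j$. Also $|A^j|\ge e^{-(2q+3)m\delta N^2}|A^{j-1}|$, so (i) applies at all $J$ steps. Finally put
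$$\phi_j(x,H)=x+\rho T_j\big(\Theta_w(x')-x'\big),\quad\text{where }x'=T_j^*\big(\rho x+\sqrt{1-\rho^2}\,H\big).$$
As a function of $x$ this has Lipschitz constant at most $(1-\rho^2)+\rho^2=1$. Let $\Psi_j(x)=\E\,\Psi_{j-1}(\phi_j(x,H))$, the mean being over a Ginibre matrix $H$.

\emph{The Gaussian matrices.} Let $G_J,H_1,\dots,H_J$ be independent Ginibre matrices, independent of $\mathcal F_J$. Define $G_{j-1}=\phi_j(G_j,H_j)$ downwards. We claim that $G_j$ is a Ginibre matrix independent of $(\mathcal F_j,H_1,\dots,H_j)$. If this holds for $j$, then
$$G''=T_j^*\big(\rho G_j+\sqrt{1-\rho^2}\,H_j\big)\quad\text{and}\quad H'=\sqrt{1-\rho^2}\,G_j-\rho H_j$$
are independent Ginibre matrices, independent of $\mathcal F_j$. With $G'=\Theta_w(G'')$ we have
\begin{equation}\label{eq:mix}
G_{j-1}=\rho T_jG'+\sqrt{1-\rho^2}\,H' .
\end{equation}
By Lemma \ref{lem:couple}, this is a Ginibre matrix independent of $(\mathcal F_{j-1},T_j)$. It does not involve $H_1,\dots,H_{j-1}$, so the claim follows by induction. In particular $\E[G_0\mid\mathcal F_j,G_j]=\Psi_j(G_j)$.

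\emph{The error.} Put $e_j=G_0-\alpha^jG_j-\sigma\sum_{i\le j}\alpha^iv_i$. Then $e_0=0$ and $e_j=e_{j-1}+\alpha^jp_j$, where
$$p_j=\rho T_jR+\tfrac12\sigma^2G_{j-1}$$
and $R$ is the remainder of Lemma \ref{lem:couple} at step $j$. Thus $\|p_j\|_{L^2}\le2\sigma\sqrt\eta$. We prove by induction that
\begin{equation}\label{eq:err}
\|e_j\|_{L^2}^2\le16\eta(1-\alpha^j).
\end{equation}

Given $\mathcal F_{j-1}$ and $G_{j-1}$, the matrices $e_{j-1}$ and $p_j$ are independent. Call their conditional means $\bar e(G_{j-1})$ and $\bar p(G_{j-1})$. We fix $\mathcal F_{j-1}$ and expand these vector fields in Hermite polynomials. The field $\bar e$ differs from $\Psi_{j-1}-\alpha^{j-1}\mathrm{id}$ by a constant. Its component of degree one is therefore $L$.

Let $r(x)=\E[R\mid G'=x]$, with components $r_d$ of degree $d$. By \eqref{eq:mix} and Mehler's formula,
$$\bar p(x)=\tfrac12\sigma^2x+\sum_{d\ge0}\rho^{d+1}\,\E\big[T_j\,r_d(T_j^*x)\big],$$
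where the mean is over $T_j$. The random sign cancels the terms with $d$ even. The terms with $d\ge3$ have total norm at most $\rho^4\sqrt\delta$. The component of degree one is $\rho^2\,\E[T_jL'T_j^*]$, with $L'=r_1+\frac\delta2\,\mathrm{id}$. Lemma \ref{lem:couple} gives $|L'|\le\sqrt\delta$ and $|c(L')|\le\eta\delta$. Hence, by \eqref{eq:rot},
$$\E[\langle e_{j-1},p_j\rangle\mid\mathcal F_{j-1}]\le\rho^2\Big(\eta\delta|L|+(2\gamma+q^{-1/2}|L|)\sqrt\delta\Big)+\rho^4\sqrt\delta\,\|\bar e\|,$$
where $\|\bar e\|\ge|L|$ is the Gaussian $L^2$-norm of $\bar e$.

The induction hypothesis gives $\E\|\bar e\|\le\|e_{j-1}\|_{L^2}\le\min(1,\sqrt{\Lambda\delta})$. By the choice of $q$, $\rho$ and $\gamma$ we conclude that $\E\langle e_{j-1},p_j\rangle\le2\eta\sigma^2$. So
$$\|e_j\|_{L^2}^2\le\|e_{j-1}\|_{L^2}^2+8\eta\sigma^2\alpha^j .$$
Since $\sigma^2\sum_{i\le j}\alpha^i=2(1-\alpha^j)$, this proves \eqref{eq:err}.

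\emph{Conclusion.} Let $\pi$ be an element of $A^J$, determined by $\mathcal F_J$. Put $G=G_0$, $\widetilde G=G_J$, and
$$Y=\frac\sigma s\sum_j\alpha^jy_j,\qquad\Sigma=\frac\sigma s\sum_j\alpha^jv_j .$$
Then $Y$ ranges over a finite set $\mathcal Y$ that does not depend on $n$, and $\|\pi(Y)-\Sigma\|_2\le3\eps_1\sqrt J=\sqrt\eta$. By \eqref{eq:err}, $\|e_J\|_{L^2}\le5\sqrt\eta\,s$, and \eqref{eq:clt} follows.

Each $v_j$ is unitary and is symmetric given $\mathcal F_{j-1}$. For a symmetric random unitary $v$, a fixed matrix $x$ and real $t$, one has $\E\tr|x+tv|^2=\tr|x|^2+t^2$ and $\E\tr|x+tv|^4\le\tr|x|^4+6t^2\tr|x|^2+t^4$. Summing over $j$ gives the moments of $\Sigma$.
\end{proof}

We use this proposition twice. The first use raises the uncontrolled constant $\delta_0$ of Lemma \ref{lem:base} to a universal one.

\begin{proposition}\label{prop:supply}
For each $\eta\in(0,10^{-4}]$ there are $c\in(0,1]$ and $K_1$, depending only on $\eta$, with the following property. For some finite $S\subset\F$ and all large $n$, $O_\eta(S,A)\ge c$ whenever $|A|\ge e^{K_1N^2}$.
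\end{proposition}
\begin{proof}
Let $C=C(1/100,\eta)$ be as in Lemma \ref{lem:zoom}. Take an integer $\Lambda\ge12000\,C$, and put $c=1/\Lambda$. Let $\eps_1$ and $B$ be as in Proposition \ref{prop:clt}. Put $m=3C(\eps_1,\eta)$ and $\gamma_0=\min(\gamma(1/100,\eta),\gamma(\eps_1,\eta))$. All these numbers depend only on $\eta$. Decrease $\delta_0$ so that $c/\delta_0$ is a power of two, and choose $k$ with $k^{-2}\le\delta_0$.

Let $\mathcal P(\delta,K)$ be the assertion that, for some finite $S$ and all large $n$, every $(k,\gamma_0)$-pinned set $A$ with $|A|\ge e^{KN^2}$ has $O_\eta(S,A)\ge\delta$. Lemma \ref{lem:base} gives $\mathcal P(\delta_0,1)$. We claim that
$$\mathcal P(\delta,K)\ \Longrightarrow\ \mathcal P(2\delta,K+Bm\delta)\qquad(\delta_0\le\delta\le c).$$
Iterating gives $\mathcal P(c,1+Bmc)$. By \eqref{eq:vol}, every set has a pinned subset of relative size at least $(\gamma_0/5)^{2|E|N^2}$. So the claim implies the proposition.

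Let $S$ witness $\mathcal P(\delta,K)$, and let $S',\mathcal Y,\lambda,s$ be as in Proposition \ref{prop:clt}. For $Y\in\mathcal Y$, the nearest element of $M$ of norm at most $10$ lies at distance $\|(|Y|-10)_+\|_2$ from $Y$. It is $5$ times a sum of two unitaries. So there are $u_Y',u_Y''\in\F$ such that, for large $n$ and all $\pi\in\Omega_n$,
$$\|\pi(Y)-5\pi(u'_Y+u''_Y)\|_2\le\|(|\pi(Y)|-10)_+\|_2+0.01 .$$
Let $S''$ be the union of the sets given by Lemma \ref{lem:zoom} for the elements of $S'$ at precision $\eps_1$, and for all the $u_Y',u_Y''$ at precision $1/100$.

Suppose that $A$ is pinned, that $|A|\ge e^{(K+Bm\delta)N^2}$, and that $O_\eta(S'',A)<2\delta$. Then (i) holds by $\mathcal P(\delta,K)$, and (ii) holds by Lemma \ref{lem:zoom}. So we have \eqref{eq:clt}.

Lemma \ref{lem:zoom} also bounds $C_{1/100}(u'_Y,A)$ and $C_{1/100}(u''_Y,A)$ by $3C\delta$. Replace $\pi(u'_Y)$ and $\pi(u_Y'')$ by representatives of their cells in $5\pi(u'_Y+u''_Y)$. We obtain a function $\widehat Y$ of $(\pi,Y)$ with $\|\widehat Y\|\le10$, which takes at most $e^{7C\delta N^2}$ values. Since $(t-10)_+\le t^2/40$ and $\E\tr|\Sigma|^4\le3$,
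$$\|\pi(Y)-\widehat Y\|_{L^2}\le\sqrt3/40+0.01+0.01+0.1\le0.17 .$$
Also $\|\pi(Y)\|_{L^2}\in[0.99,1.01]$, and $\widehat Y$ is independent of $\widetilde G$. Hence \eqref{eq:clt} gives $\E\langle G,\widehat Y\rangle\ge s/2$.

On the other hand, the standard bound for a maximum of Gaussian variables gives $\E\langle G,\widehat Y\rangle\le10\sqrt{7C\delta}$. So $s^2\le2800\,C\delta$. But $\Lambda\delta\le1$ implies
$$s^2\ge(1-\eta)(1-e^{-2\Lambda\delta/3})\ge\Lambda\delta/4\ge3000\,C\delta .$$
This contradiction proves the claim, with $S''$ as witness.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gauss}]
Take $\eta\le10^{-4}$ with $8\sqrt\eta\le\eps$, and let $c,K_1,S$ be as in Proposition \ref{prop:supply}. Choose $\Lambda$ with $e^{-\Lambda c/3}\le\sqrt\eta$. Apply Proposition \ref{prop:clt} with $\delta=c$ and $m=2c^{-1}\log(5/\eps_1)$, and put $K(\eps)=K_1+Bmc$. For $A=A_n$, condition (i) holds by Proposition \ref{prop:supply} and condition (ii) holds by \eqref{eq:vol}. Hence $\|G-s\pi(Y)\|_{L^2}\le7\sqrt\eta$.

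For each $Y\in\mathcal Y$, the distance from $G$ to $\{\pi(sY):\pi\in A_n\}$ is a $1$-Lipschitz function of $G$. Its variance is therefore at most $(2N^2)^{-1}$. The minimum of these finitely many distances has mean at most $7\sqrt\eta$. So, along a subsequence, one fixed $Y$ has mean distance at most $7\sqrt\eta+o(1)$. The element $sY$ has the required property.
\end{proof}

\section{Freeness inside factors of infinite entropy.}

Assume now that $h(M)=\infty$ and $h(P:M)<\infty$. By a \emph{blurred algebra} we mean an algebra $W^*(P,V+Z,Z')$, where $V$ is a finite self-adjoint tuple in $M$ and $(Z,Z')$ is a noise. Rescaling $V$ shows that the algebra of Theorem \ref{thm:B} is blurred. The ambient algebra will be enlarged when necessary, and $\mathsf E_{\mathcal A}$ denotes the trace-preserving conditional expectation onto $\mathcal A$.

\begin{theorem}\label{thm:embed}
Let $Q$ be a blurred algebra, let $x_1,\dots,x_r\in Q$ and $a_1,\dots,a_r\in M$, and let $\eps>0$. Then there is a trace-preserving embedding $\theta:Q\to M$, equal to the identity on $P$, such that $\|\theta(x_i)-a_i\|_2\le\|x_i-a_i\|_2+\eps$ for all $i$.
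\end{theorem}

We first find a pair in $M$ that is as hard to estimate from noisy observations as a free semicircular pair would be.

\begin{lemma}\label{lem:mmse}
Let $V\in M_\sa^m$, let $Z$ be a noise of length $m$, and let $B_s$ be a two-dimensional free Brownian motion free from $W^*(M,Z)$. For $Y\in M_\sa^2$ put
$$y_s=sY+B_s,\qquad\mathcal A_s=W^*(P,\,V+Z,\,y_r:r\le s),\qquad\mu(s)=\|Y-\mathsf E_{\mathcal A_s}Y\|_2^2 .$$
For all $T,\eps>0$ one can choose $Y$ with $\|Y_i\|\le3$ and $\|Y\|_2^2\le2+\eps$, such that
$$\int_0^T\mu(s)\,ds\ge2\log(1+T)-\eps .$$
\end{lemma}
\begin{proof}
Let $\eps'>0$ be small. Choose uniformly bounded self-adjoint tuples $V^{(l)}$ in $C^*(\F)$ whose images converge to $V$ in $\|\cdot\|_2$. For an ensemble put $V_\pi=\pi(V^{(l(n))})$, where $l(n)\to\infty$ so slowly that the $V_\pi$ are microstates of $V$ jointly with the $\pi(g)$.

By a volume estimate, $V_\pi$ has diameter at most $\eps'$ on some $A_n\subset\Omega_n$ of relative size at least $e^{-K'N^2}$. Here $K'$ depends only on $V$ and $\eps'$. By Lemma \ref{lem:ens} we may take the ensemble so large that $|A_n|\ge e^{K(\eps')N^2}$. Let $Y'\in\CF$ be given by Theorem \ref{thm:gauss}, and pass to its subsequence.

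Let $X=(X_1,X_2)$ be a pair of independent normalized GUE matrices. Let $\pi\in A_n$ minimize the distance from $\pi(Y')$ to the Ginibre matrix $(X_1+iX_2)/\sqrt2$. With $f(x)=\max(-3,\min(x,3))$, put
$$Y=\big(f(\sqrt2\,\Re Y'),\,f(\sqrt2\,\Im Y')\big),$$
and define $Y^N$ from $\pi(Y')$ in the same way. Applying $f$ is the nearest-point projection onto the self-adjoint matrices of norm at most $3$. These contain $X_1,X_2$ with probability tending to one. Hence $\|Y^N-X\|_{L^2}\le2\eps'$ for large $n$, and $\|Y\|_2\le\sqrt2+2\eps'$.

Let $Z^N$ be a GUE $m$-tuple and $B^N_s$ a pair of normalized Hermitian Brownian motions, independent of each other and of $X$. Put $U^N=V_\pi+Z^N$ and $y^N_s=sY^N+B^N_s$. Let $\mu_N(s)$ be the least mean square error in estimating $Y^N$ from $U^N$ and $(y^N_r)_{r\le s}$.

The relation between mutual information and mean square error in a Gaussian channel \cite{gsv}, followed by the chain rule and data processing, gives
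$$\frac{N^2}2\int_0^T\mu_N(s)\,ds=I(Y^N;y^N_T\mid U^N)\ge I(X;y_T^N)-I(V_\pi;U^N).$$
The capacity bound for a Gaussian channel gives $I(V_\pi;U^N)\le N^2\eps'^2/2$. Also $\|X-y_T^N/(1+T)\|_{L^2}\le\sqrt{2/(1+T)}+2\eps'$. Since $X$ is an isotropic Gaussian vector of dimension $2N^2$, the rate-distortion bound gives
$$I(X;y^N_T)\ge-2N^2\log\big((1+T)^{-1/2}+\sqrt2\,\eps'\big).$$
For small $\eps'$ and large $n$ we thus have $\int_0^T\mu_N\ge2\log(1+T)-\eps$.

It remains to compare $\mu_N$ with $\mu$. Let $p$ be a pair of polynomials in finitely many $u_i\in P$, in $V+Z$, and in finitely many $y_r$ with $r\le s$. Evaluate it at $\pi_0(u_i)$, $U^N$ and $y_r^N$, for a fixed $\pi_0\in A_n$. This is an admissible estimator of $Y^N$. By (E3) and the asymptotic freeness of GUE matrices from independent bounded matrices \cite{v98}, its mean square error tends to $\|Y-p\|_2^2$. Such $p$ are $\|\cdot\|_2$-dense in $\mathcal A_s^2$, so $\mu(s)\ge\limsup\mu_N(s)$. The functions $\mu_N$ are uniformly bounded, and Fatou's lemma finishes the proof.
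\end{proof}

\begin{lemma}\label{lem:innov}
Let $V\in M_\sa^m$, let $Z$ be a noise of length $m$, and let $\eps>0$. There are $Y\in M^2_\sa$ with $\|Y_i\|\le3$, and a free pair $W$ of $(0,1)$-semicircular variables, such that
\begin{enumerate}
\item[(a)] $W$ is free from $W^*(P,V+Z)$;
\item[(b)] $\|W-Y\|_2\le\eps$;
\item[(c)] $W^*(P,V+Z,W)$ is contained in a blurred algebra.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose $T$ and $\eps'$ with $4/(1+T)+5\eps'\le\eps^2$, and take $Y$ from Lemma \ref{lem:mmse} for $T$ and $\eps'$. The bounded martingale $\widehat Y_s=\mathsf E_{\mathcal A_s}Y$ is $\|\cdot\|_2$-continuous off a countable set. Put
$$W_s=\int_0^s\frac{dy_r-\widehat Y_r\,dr}{1+r}=\int_0^s\frac{dB_r}{1+r}+\int_0^s\frac{Y-\widehat Y_r}{1+r}\,dr .$$
The first expression shows that $W_s\in\mathcal A_s^2$.

Let $F$ be a monomial in two variables with coefficients in $\mathcal A_0$. Write $\mathcal D_i$ for the cyclic derivatives and $\partial_i$ for the free difference quotients. The free It\^o formula \cite{bs} gives, for almost every $s$,
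$$\frac d{ds}\tau(F(W_s))=\sum_{i=1}^2\left[\frac{\tau\big(\mathcal D_iF(W_s)\,(Y-\widehat Y_s)_i\big)}{1+s}+\frac{(\tau\otimes\tau)\big(\partial_i\mathcal D_iF(W_s)\big)}{2(1+s)^2}\right].$$
The first term vanishes, because $\mathcal D_iF(W_s)\in\mathcal A_s$. The second involves only monomials of lower degree. The process $\int_0^s(1+r)^{-1}dB_r$ satisfies the same equations with the same initial values. By induction on the degree, the two processes have the same moments over $\mathcal A_0$ at each time. So $W_T$ is a free semicircular pair of variance $T/(1+T)$, free from $\mathcal A_0$.

Let $Z''$ be a free $(0,1)$-semicircular pair which is free from all the preceding variables, and put $W=W_T+(1+T)^{-1/2}Z''$. This proves (a).

Using $y_s/(1+s)$ as an estimator of $Y$, we see that the function
$$g(s)=\frac2{1+s}+\frac{\eps'}{(1+s)^2}-\mu(s)$$
is non-negative. By Lemma \ref{lem:mmse}, $\int_0^Tg\le2\eps'$. Therefore
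$$\sum_i\tau(Y_iW_i)=\int_0^T\frac{\mu(s)}{1+s}\,ds\ge\frac{2T}{1+T}-2\eps' .$$
Hence $\|W-Y\|_2^2\le4/(1+T)+5\eps'$, which is (b).

Finally, $y_s=\frac sTy_T+(B_s-\frac sTB_T)$. So $\mathcal A_T$ is generated by $P$, by $V+Z$, by $\sqrt T\,Y+B_T/\sqrt T$, and by the bridge $B_s-\frac sTB_T$. The bridge is generated by a countable semicircular family, which forms a noise together with $Z$, $B_T/\sqrt T$ and $Z''$. This proves (c).
\end{proof}

The next lemma moves a blurred algebra close to $M$ without changing its isomorphism type.

\begin{lemma}\label{lem:step}
Let $Q$, $x_i$, $a_i$ and $\eps$ be as in Theorem \ref{thm:embed}. There are a blurred algebra $Q'$ and a trace-preserving embedding $\theta:Q\to Q'$, equal to the identity on $P$, such that for all $i$
$$\|\theta(x_i)-\mathsf E_M\theta(x_i)\|_2\le\eps,\qquad\|\theta(x_i)-a_i\|_2\le\|x_i-a_i\|_2+\eps .$$
\end{lemma}
\begin{proof}
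Write $Q=W^*(P,V+Z,Z')$. The joint law of $M$ and a noise is determined by the length of the noise, and $L(\F_2)$ contains $L(\F_\infty)$. We may therefore assume that $(Z,Z')$ lies in $W^*(X)$ for a noise $X$ of length two.

Let $U$ be the tuple formed by $V$ and the real and imaginary parts of the $a_i$. Let $Z^\circ$ be a tuple of the same length such that $(X,Z^\circ)$ is a noise. For $0<\kappa<1$ put $U_\kappa=U+\kappa Z^\circ$, and let $V_\kappa$ and $a_{i,\kappa}$ be the corresponding perturbations of $V$ and $a_i$. The family $(V_\kappa-V+\sqrt{1-\kappa^2}\,Z,\,Z')$ is again a noise. Hence
$$V+Z\mapsto V_\kappa+\sqrt{1-\kappa^2}\,Z,\qquad Z'\mapsto Z'$$
defines a trace-preserving embedding $\theta_\kappa:Q\to W^*(P,U_\kappa,X)$ which fixes $P$. As $\kappa\to0$, $\theta_\kappa(x)\to x$ in $\|\cdot\|_2$ for each $x\in Q$.

Choose polynomials $p_i$ with coefficients in $P$ such that $\|x_i-p_i(U,X)\|_2<\eps/4$. Then fix $\kappa$ so small that, for all $i$,
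\begin{align*}
\|\theta_\kappa(x_i)-p_i(U_\kappa,X)\|_2&\le\eps/2,\\
\|\theta_\kappa(x_i)-a_{i,\kappa}\|_2+\|a_{i,\kappa}-a_i\|_2&\le\|x_i-a_i\|_2+\eps,\\
\|p_i(U_\kappa,Y)-p_i(U,Y)\|_2&\le\eps/4\quad\text{whenever }\|Y_1\|,\|Y_2\|\le3 .
\end{align*}
Apply Lemma \ref{lem:innov} to $U/\kappa$ and $Z^\circ$, with $W$ so close to $Y$ that $\|p_i(U_\kappa,W)-p_i(U_\kappa,Y)\|_2\le\eps/4$ for all $i$.

Both $X$ and $W$ are semicircular pairs free from $W^*(P,U_\kappa)$. So there is a trace-preserving isomorphism
$$\iota:W^*(P,U_\kappa,X)\to W^*(P,U_\kappa,W)$$
which fixes $P$ and $U_\kappa$ and sends $X$ to $W$. Put $\theta=\iota\theta_\kappa$. Its range lies in a blurred algebra by Lemma \ref{lem:innov}(c). The element $\theta(x_i)$ is within $\eps$ of $p_i(U,Y)\in M$, which gives the first estimate. The second holds because $\iota$ fixes $a_{i,\kappa}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:embed}]
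Let $(d_j)$ be a $\|\cdot\|_2$-dense sequence in the unit ball of $Q$, and put $\eps_k=2^{-k}\eps$. Start from $\theta_0=\mathrm{id}$. Obtain $\theta_k$ by composing $\theta_{k-1}$ with the embedding of Lemma \ref{lem:step}, applied with error $\eps_k$ to the pairs
$$(\theta_{k-1}(x_i),\,a_i),\quad i\le r,\qquad\text{and}\qquad(\theta_{k-1}(d_j),\,\mathsf E_M\theta_{k-1}(d_j)),\quad j\le k .$$
For $j<k$ we then have
$$\|\theta_k(d_j)-\mathsf E_M\theta_k(d_j)\|_2\le\eps_k,\qquad\|\mathsf E_M\theta_k(d_j)-\mathsf E_M\theta_{k-1}(d_j)\|_2\le\eps_{k-1}+\eps_k .$$
So for every $x\in Q$ the bounded sequence $\mathsf E_M\theta_k(x)$ converges in $\|\cdot\|_2$ to some $\theta(x)\in M$, and $\|\theta_k(x)-\mathsf E_M\theta_k(x)\|_2\to0$. It follows that $\theta$ is a trace-preserving $*$-homomorphism, hence a normal embedding. It fixes $P$, and $\|\theta(x_i)-a_i\|_2\le\|x_i-a_i\|_2+\sum_{k\ge1}\eps_k$.
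\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:A} and \ref{thm:B}]
Theorem \ref{thm:A}(a) is Theorem \ref{thm:embed} for $Q=W^*(P,Z')$ with $Z'$ infinite. Part (b) follows because amenable subalgebras have $h(P:M)\le0$. For part (c), take a Haar unitary $u\in M$ free from $W^*(b)$ and put $y=ub$.

Theorem \ref{thm:B}(a) is Theorem \ref{thm:embed} applied to the pairs $(V_i+\sqrt t\,Z_i,V_i)$. For part (b), note that $M$ has microstates, since $h(M)=\infty$. Hence $V+\sqrt t\,Z$ has finite microstates free entropy (see \cite{v98,brown}), and so does its image under $\theta$. Now let $t$ and $\eps$ tend to zero.
\end{proof}

\end{document}
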